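\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NT}{\mathcal{NT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bt}{\mathbf{t}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Convergence to equilibrium]{Convergence to equilibrium for\\ $*$-commuting local homeomorphisms}
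\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two $*$-commuting local homeomorphisms of a compact metric space, both expanding and mixing. We prove that if a measure satisfies a subinvariance relation for one map, uniformly along its orbit, then almost every point equidistributes under the other map, with an exponential bound on deviations. No algebraic structure is assumed. It follows that the simplex of KMS states of the associated Nica--Toeplitz algebra contains exactly one state whose measure is invariant under the maps. It also follows that every one-dimensional bipermutive cellular automaton, linear or not, randomises every Bernoulli, Markov or shift-invariant Gibbs measure of full support.
\end{abstract}

\keywords{$*$-commuting maps; KMS state; subinvariance; measure rigidity; cellular automaton; randomisation.}
\subjclass[2020]{37A25, 37B15, 37D35, 46L55}

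\maketitle

\section{Introduction}

Suppose that $g$ and $h$ are commuting local homeomorphisms of a compact space $Z$. They \emph{$*$-commute} if $h$ carries each fibre $g^{-1}(z)$ bijectively onto $g^{-1}(h(z))$. Multiplication by $2$ and by $3$ on the circle is one such pair, and the one-sided shift and a bipermutive cellular automaton form another. Afsar, an Huef and Raeburn \cite{AaHR} built a product system from a family of such maps, and determined the KMS states of its Nica--Toeplitz algebra at low temperature. These states correspond to the probability measures on $Z$ which satisfy a subinvariance relation, and there are very many of them. Later work treats more general product systems and all temperatures \cite{ALN,Kak}.

A list of equilibrium states leaves two basic questions open. Think of $g$ as translation in space and of $h$ as evolution in time. Which of the states are invariant under both maps? And does a state which is invariant in space approach one of these as time passes?

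For group endomorphisms these questions have a long history. Rudolph \cite{Rud} proved that Lebesgue measure is the only ergodic measure of positive entropy for multiplication by $2$ and $3$. Host \cite{Host} proved that if $\mu$ is ergodic with positive entropy for one of these maps, then $\mu$-almost every point equidistributes under the other (see also \cite{HS}). Miyamoto \cite{Miy} and Lind \cite{Lind} discovered that the automaton $x_i\mapsto x_i+x_{i+1}$ on $\{0,1\}^\Z$ drives every Bernoulli measure of full support to the uniform one, in Ces\`aro mean. This is called \emph{randomisation}, and it is a model for the second law of thermodynamics. It has been extended to many automata whose rules are built from groups \cite{FMMN,PY,HMM,Piv03,HST}.

Simulations suggest that the group structure is irrelevant, and that all bipermutive automata randomise; the problem is discussed in \cite{KT,Taa,HST}. Kari and Taati \cite{KT} showed that such an automaton preserves no regular Gibbs measure except the uniform one. But to our knowledge convergence has remained open for general bipermutive rules, even for Bernoulli measures and Ces\`aro means.

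Here we show that $*$-commutativity is all the structure one needs. Suppose that $g$ and $h$ are expanding and mixing. They then share a canonical equilibrium measure $\lambda$. Let $\mu$ be a measure under which the conditional probabilities on the fibres of $g$ are bounded below, at every point along the $g$-orbit. When $\mu$ is $g$-invariant, this is exactly the subinvariance relation of \cite{AaHR}. We prove that for every real continuous $f$ and every $\varepsilon>0$ there is $c>0$ such that
\[
\mu\Big\{x:\Big|\frac1T\sum_{t<T}f(h^t(x))-\int f\,d\lambda\Big|\geq\varepsilon\Big\}\leq e^{-cT}\quad\text{for all large }T.
\]
So $\mu$-almost every $h$-orbit equidistributes, and $h^t_*\mu\to\lambda$ along a set of times of density one. These last two conclusions hold for a much larger class of $g$-invariant measures. When $g$ is two-to-one, it includes every measure with trivial tail other than a point mass. This answers both questions above for expanding maps, and it solves the randomisation problem for bipermutive automata in one dimension. For multiplication by $2$ and $3$, Host's theorem covers invariant measures that ours does not, but his hypothesis of positive entropy is too weak in our generality (Remark~\ref{sharp}).

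The idea of the proof is as follows. We realise $\mu$ by tossing a coin at each position along the $g$-orbit, in such a way that heads means ``choose uniformly from the fibre''. Because the maps $*$-commute, a uniform choice stays uniform under $h^t$. The coins do not change with time, and this forces a window seen at a random time to contain almost no information about them. So the window looks as though every coin had come up heads.

Several ingredients have antecedents. Transporting conditional measures on the fibres of one map by the other is the mechanism of \cite{Rud,Host}. It was applied to automata in \cite{HMM} and by Pivato \cite{Piv05}, who showed that under ergodicity hypotheses the fibre measures of a jointly invariant measure are uniform on their supports. The coins are a Doeblin splitting, related to the regeneration used in \cite{FMMN}. Our choice of scale is a version of Tao's entropy decrement argument \cite{Tao}.

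\subsection*{Outline}
We collect background in \S\ref{sec2}. In \S\ref{sec3} we state the main theorem and reduce it to one estimate, Proposition~\ref{key}. We prove two entropy inequalities in \S\ref{sec4}, and the estimate in \S\ref{sec5}. In \S\ref{sec6} we draw the consequences for KMS states, and in \S\ref{sec7} we treat cellular automata and the associated $2$-graphs.

\section{Notation and conventions}\label{sec2}

\subsection{Expanding maps}
Throughout, $Z$ is a compact metrisable space with Borel $\sigma$-algebra $\BB$. We call a surjective local homeomorphism $g:Z\to Z$ \emph{expanding} if it has an \emph{expansive constant}: a number $s>0$ such that $\dist(g^jx,g^jy)\leq s$ for all $j\geq0$ implies $x=y$. This property does not depend on the metric. The map is \emph{mixing} if for all nonempty open $U$ and $V$ we have $g^n(U)\cap V\neq\emptyset$ for all large $n$. We use two standard facts about an expanding map $g$.
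\begin{itemize}
\item[(E1)] There are a compatible metric and $\rho_0>0$ such that, whenever $\dist(gy,z)\leq\rho_0$, some $y'\in g^{-1}(z)$ satisfies $\dist(y,y')\leq\dist(gy,z)$. See \cite{Red} and \cite[Chapter~4]{PU}.
\item[(E2)] Suppose that $g$ is mixing and that every fibre has $d$ points, and put $(\LL_gf)(z)=d^{-1}\sum_{g(y)=z}f(y)$. Then there is a probability measure $\lambda_g$ of full support such that $\LL_g^nf\to\int f\,d\lambda_g$ uniformly for every $f\in C(Z)$. See \cite{Wal} and \cite[Chapter~5]{PU}.
\end{itemize}

\subsection{$*$-commuting maps}
Commuting maps $g$ and $h$ \emph{$*$-commute} if $h(x)=g(y)$ implies that there is a unique $w$ with $g(w)=x$ and $h(w)=y$ \cite[\S10]{ER}. This condition is symmetric in $g$ and $h$, and it implies that
\begin{equation}\label{star}
h^t:g^{-1}(z)\to g^{-1}(h^tz)\ \text{ is a bijection for all }z\in Z\text{ and }t\geq0.
\end{equation}
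An \emph{expanding pair} $(g,h)$ consists of two $*$-commuting maps which are both expanding and mixing. We write
\[
A_Tf:=\frac1T\sum_{t=0}^{T-1}f\circ h^t\qquad\text{and}\qquad \lambda(f):=\int f\,d\lambda.
\]

\begin{lemma}\label{basic}
Let $(g,h)$ be an expanding pair.
\begin{itemize}
\item[(a)] All fibres of $g$ have the same cardinality $d$, and similarly for $h$. The measures $\lambda_g$ and $\lambda_h$ coincide, and this \emph{equilibrium measure} $\lambda$ is invariant under $g$ and $h$. If $g^m$ is injective on a closed set $O$, then $\lambda(O)=d^{-m}\lambda(g^m(O))$.
\item[(b)] For real $f\in C(Z)$ and $\varepsilon>0$ there is $a>0$ such that $\lambda\{A_\ell f\geq\lambda(f)+\varepsilon\}\leq e^{-a\ell}$ for all large $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $z\mapsto|g^{-1}(z)|$ is locally constant, and it is $h$-invariant by \eqref{star}. Since $h$ is mixing, it is constant. The same applies to $h$. By (E2), $\lambda_g$ is the only probability measure fixed by $\LL_g^*$, and likewise for $h$. The operators $\LL_g$ and $\LL_h$ commute, so $\LL_h^*\lambda_g=\lambda_g$, and hence $\lambda_g=\lambda_h$. The rest of (a) follows from $\LL_g(f\circ g)=f$, $\LL_h(f\circ h)=f$ and $\LL_g^m1_O=d^{-m}1_{g^m(O)}$.

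For (b), choose $j$ with $\|\LL_h^jf-\lambda(f)\|_\infty\leq\varepsilon/2$. Put $u=\sum_{i<j}\LL_h^if$ and $w=u-(\LL_hu)\circ h$. Then $f=\LL_h^jf+w+(\LL_hu)\circ h-\LL_hu$, and so
\[
A_\ell f\leq\lambda(f)+\varepsilon/2+A_\ell w+2\|u\|_\infty/\ell.
\]
The conditional expectation of $w$ given $h^{-1}\BB$ is $(\LL_hw)\circ h=0$. Thus the functions $w\circ h^t$ are bounded reverse martingale differences for $\lambda$, and (b) follows from the Azuma--Hoeffding inequality.
\end{proof}

\subsection{Measures and the subinvariance relation}\label{measures}
As in \cite[\S4]{AaHR}, for a finite measure $\nu$ we define $R\nu$ by
\[
\int f\,d(R\nu)=\int\sum_{g(y)=z}f(y)\,d\nu(z).
\]
Let $\mu$ be a probability measure on $Z$, and put $\mu_n:=g^n_*\mu$. Disintegrating $\mu_n$ over $g$ gives Borel functions $p_n:Z\to[0,1]$, summing to $1$ on each fibre of $g$, such that $d\mu_n=p_n\,d(R\mu_{n+1})$. Thus if $x$ has law $\mu$, then $p_n(y)$ is the conditional probability that $g^nx=y$, given that $g^{n+1}x=g(y)$. For $\delta>0$ we set
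\[
W_n^\delta:=\{z:p_n(y)\geq\delta\text{ for all }y\in g^{-1}(z)\}.
\]
We say that $\mu$ has \emph{finite energy} with constant $\delta\in(0,1]$ if
\begin{equation}\label{fe}
\mu_n\geq\delta R\mu_{n+1}\quad\text{for all }n\geq0,
\end{equation}
or equivalently if $\mu_{n+1}(W_n^\delta)=1$ for all $n$. If $\mu$ is $g$-invariant and $\delta=e^{-\beta}$, then \eqref{fe} is the subinvariance relation $\mu\geq e^{-\beta}R\mu$.

When $\mu$ is $g$-invariant we take $p_n$ and $W_n^\delta=W^\delta$ independent of $n$, and we put $W:=\bigcup_{\delta>0}W^\delta$. We call $\mu$ \emph{nondegenerate} if
\[
\EE_\mu(1_W\mid\BB_\infty)>0\ \text{ almost everywhere, where }\ \BB_\infty:=\bigcap_{n}g^{-n}\BB.
\]
This holds if $\mu(W)=1$. It also holds if $\mu(W)>0$ and the tail $\BB_\infty$ is trivial modulo $\mu$.

\subsection{Entropy}
We write $H$ for Shannon entropy, $I$ for mutual information and $D$ for relative entropy, all with natural logarithms. Besides the chain rules we use the following facts \cite{CT}.
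\begin{itemize}
\item[(I1)] Pinsker's inequality: $\|P-P'\|_1\leq\sqrt{2D(P\|P')}$. So for finite-valued $U$ and $V$, the expected $\ell^1$-distance between their joint law given a $\sigma$-algebra $\GG$ and the product of their laws given $\GG$ is at most $\sqrt{2I(U;V\mid\GG)}$.
\item[(I2)] If two distributions on $M$ points differ by at most $s$ on every event, then their entropies differ by at most $s\log M+\log2$. (Couple them and apply Fano's inequality.)
\item[(I3)] A probability vector $r$ with $d$ entries has entropy at least $\log d-d\sum_v|r(v)-1/d|$. (Indeed, $\sum_vr(v)\log(dr(v))\leq d\sum_v(r(v)-1/d)^2$.)
\end{itemize}

\section{Convergence to the equilibrium measure}\label{sec3}

\begin{thm}\label{main}
Let $(g,h)$ be an expanding pair on $Z$ with equilibrium measure $\lambda$, and let $\mu$ be a probability measure on $Z$.
\begin{itemize}
\item[(a)] Suppose that $\mu$ has finite energy with constant $\delta$. For every real $f\in C(Z)$ and $\varepsilon>0$ there are $c>0$ and $T_0$, depending on $\mu$ only through $\delta$, such that
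\[
\mu\{x:|A_Tf(x)-\lambda(f)|\geq\varepsilon\}\leq e^{-cT}\quad\text{for all }T\geq T_0.
\]
\item[(b)] Suppose that $\mu$ has finite energy, or that $\mu$ is $g$-invariant and nondegenerate. Then for $\mu$-almost every $x$ we have $A_Tf(x)\to\lambda(f)$ for all $f\in C(Z)$.
\item[(c)] Under either hypothesis of \textup{(b)}, there is a set $J\subset\N$ of density one such that $h^t_*\mu\to\lambda$ weak$^*$ as $t\to\infty$ in $J$. In particular, if $\mu$ is $h$-invariant, then $\mu=\lambda$.
\end{itemize}
\end{thm}

All three parts come from one estimate, which holds for every measure. Given a probability measure $\mu$, a number $\delta\in(0,1]$ and an integer $L\geq1$, we define
\begin{equation}\label{defu}
u_n:=\EE_\mu\big(1_{W_n^\delta}\circ g^{n+1}\mid g^{-(n+L)}\BB\big),\qquad
b_m(x):=\frac1m\big|\{0\leq n<m:u_n(x)<\delta\}\big|.
\end{equation}
So $b_m(x)$ is the proportion of positions at which, seen from $L$ steps further along the orbit, a free choice is unlikely.

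\begin{prop}\label{key}
Suppose that $f\in C(Z)$ satisfies $0\leq f\leq1$, and that $0<\varepsilon\leq1$. There is $\eta>0$ with the following property. For all $\delta\in(0,1]$ and $L\geq1$ there are $c>0$ and $T_0$ such that, for every probability measure $\mu$ and every $T\geq T_0$, the set
\[
B_T:=\{x:A_Tf(x)\geq\lambda(f)+\varepsilon,\text{ and }b_m(x)\leq\eta\text{ for all }m\geq cT\}
\]
satisfies $\mu(B_T)\leq e^{-cT}$.
\end{prop}

We prove this in \S\ref{sec5}, and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
In (a) we may rescale so that $0\leq f\leq1$ and $\varepsilon\leq1$. Finite energy implies that $u_n=1$ almost everywhere, so $b_m=0$. Now apply Proposition~\ref{key} with $L=1$ to $f$ and to $1-f$, and decrease $c$.

For measures of finite energy, (b) follows from (a), the Borel--Cantelli lemma and the separability of $C(Z)$. So suppose that $\mu$ is $g$-invariant and nondegenerate. Take $f$, $\varepsilon$ and $\eta$ as in Proposition~\ref{key}, and let $\zeta>0$. By invariance,
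\[
u_n=v_{\delta,L}\circ g^{n+1},\quad\text{where }v_{\delta,L}:=\EE_\mu\big(1_{W^\delta}\mid g^{-(L-1)}\BB\big).
\]
As $L\to\infty$, the function $v_{\delta,L}$ converges almost everywhere to $\EE_\mu(1_{W^\delta}\mid\BB_\infty)$. As $\delta\downarrow0$, this limit increases to $\EE_\mu(1_W\mid\BB_\infty)>0$. So we can choose first $\delta$ and then $L$ such that $\mu\{v_{\delta,L}<\delta\}<\zeta\eta$. By Birkhoff's theorem, $b_m$ converges almost everywhere to a function with integral less than $\zeta\eta$. Thus $\lim_mb_m<\eta$ outside a set of measure at most $\zeta$. Almost every point lies in only finitely many $B_T$, by Proposition~\ref{key} and the Borel--Cantelli lemma. Hence $\limsup_TA_Tf\leq\lambda(f)+\varepsilon$ outside a set of measure at most $\zeta$. Since $\zeta$ and $\varepsilon$ are arbitrary, and the same applies to $1-f$, part (b) follows by separability.

For (c), observe that $(g\times g,h\times h)$ is an expanding pair on $Z\times Z$ with equilibrium measure $\lambda\times\lambda$. The conditional probabilities of $\mu\times\mu$ are $p_n\otimes p_n$. So $\mu\times\mu$ has finite energy if $\mu$ does. It is also nondegenerate if $\mu$ is, because the conditional expectation of $1_{W\times W}$ given $(g\times g)^{-L}(\BB\otimes\BB)$ is the tensor square of $\EE_\mu(1_W\mid g^{-L}\BB)$. Let $f\in C(Z)$ be real with $\lambda(f)=0$. Then (b) for the product and bounded convergence give
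\[
\frac1T\sum_{t<T}\Big(\int f\,d(h^t_*\mu)\Big)^2=\int A_T(f\otimes f)\,d(\mu\times\mu)\longrightarrow0.
\]
Let $(f_j)$ be dense in the unit ball of the space of such $f$. Then the bounded sequence $t\mapsto\sum_j2^{-j}|\int f_j\,d(h^t_*\mu)|$ has Ces\`aro limit $0$. It therefore tends to $0$ along a set of density one, and this is (c).
\end{proof}

\section{Entropy at a well-chosen scale}\label{sec4}

In this section and the next we fix $f$ and $\varepsilon$ as in Proposition~\ref{key}. We give $Z$ a metric as in (E1) for $g$, and choose $\rho\in(0,\rho_0]$ such that $4\rho$ is an expansive constant for both $g$ and $h$. We say that $x$ and $y$ are \emph{$(g,m,s)$-close} if $\dist(g^jx,g^jy)\leq s$ for $0\leq j\leq m$, and similarly for $h$. By the choice of $\rho$,
\begin{equation}\label{sep}
x\text{ and }y\text{ are }(g,m,4\rho)\text{-close and }g^mx=g^my\quad\Longrightarrow\quad x=y.
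\end{equation}
Choose $\sigma\in(0,\rho]$ such that $\dist(x,y)\leq\sigma$ implies $|f(x)-f(y)|\leq\varepsilon/4$. The first lemma says that $g$ and $h$ resolve points at comparable speeds.

\begin{lemma}\label{compare}
There is an integer $C\geq1$ such that, for all $m\geq1$, points which are $(g,Cm,4\rho)$-close are $(h,m,\sigma)$-close, and points which are $(h,Cm,4\rho)$-close are $(g,m,\sigma)$-close.
\end{lemma}

\begin{proof}
The compact sets of $(g,C,4\rho)$-close pairs decrease to the diagonal as $C\to\infty$. So for large $C$, such pairs satisfy $\dist(x,y)\leq\sigma$ and $\dist(hx,hy)\leq\sigma$. Since $g$ and $h$ commute, it follows that if $x$ and $y$ are $(g,Cm,4\rho)$-close, then $hx$ and $hy$ are $(g,C(m-1),\sigma)$-close. Induction gives the first assertion, and the second is symmetric.
\end{proof}

Next we construct a finite substitute for the first $m$ digits of a point. Partition $Z$ into $q$ nonempty Borel sets of diameter at most $\rho$, and choose a point in each. Let $\pi_0(x)$ be the chosen point in the set containing $x$. For $m\geq1$, let $\pi_m(x)$ be the point of $g^{-1}(\pi_{m-1}(gx))$ which is within $\rho$ of $x$. It exists by (E1) and is unique by \eqref{sep}. Then $\pi_m$ is a Borel map with at most $qd^m$ values, we have $g\circ\pi_m=\pi_{m-1}\circ g$, and $x$ and $\pi_m(x)$ are $(g,m,\rho)$-close. By \eqref{sep}, $\pi_m$ is injective on each fibre of $g$. Since all fibres have $d$ points,
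\begin{equation}\label{digits}
\pi_m:g^{-1}(z)\to g^{-1}(\pi_{m-1}(z))\ \text{ is a bijection for all }z\in Z.
\end{equation}

The next lemma says that a bias in the time averages forces a loss of entropy in these digits.

\begin{lemma}\label{upper}
There are $\gamma>0$ and $\ell_1$ with the following property. Suppose that $\ell\geq\ell_1$, that $m=C\ell$, and that $\by$ is a random point of $Z$ with $\EE\,A_\ell f(\by)\geq\lambda(f)+3\varepsilon/4$. Then
\[
H(\pi_m(\by))\leq m(\log d-\gamma).
\]
\end{lemma}

\begin{proof}
Put $G=\{A_\ell f\geq\lambda(f)+\varepsilon/2\}$ and $G'=\{A_\ell f\geq\lambda(f)+\varepsilon/4\}$. Since $0\leq f\leq1$, the point $\by$ lies in $G$ with probability at least $\varepsilon/4$. Lemma~\ref{basic}(b) gives $a>0$ such that $\lambda(G')\leq e^{-a\ell}$ for large $\ell$.

We now count $\pi_m(G)$. For $v\in\pi_m(G)$, let $O_v$ be the set of points which are $(g,m,\rho)$-close to $v$. By (E1) and \eqref{sep}, $g^m$ maps $O_v$ bijectively onto the closed $\rho$-ball about $g^mv$. Since $\lambda$ has full support, all such balls have measure at least some $\kappa>0$. So $\lambda(O_v)\geq\kappa d^{-m}$ by Lemma~\ref{basic}(a). If $v=\pi_m(x)$ with $x\in G$, then every point of $O_v$ is $(g,m,2\rho)$-close to $x$, and hence $(h,\ell,\sigma)$-close to $x$. Thus $O_v\subset G'$. There are at most $q$ possibilities for $g^mv$, and for each of them the sets $O_v$ are disjoint by \eqref{sep}. Therefore, for large $\ell$,
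\[
|\pi_m(G)|\leq q\kappa^{-1}d^me^{-a\ell}\leq qd^me^{-a\ell/2}.
\]
Conditioning on whether $\by\in G$ gives
\[
H(\pi_m(\by))\leq\log2+\log(qd^m)-\varepsilon a\ell/8.
\]
So $\gamma=\varepsilon a/(16C)$ works for all large $\ell$.
\end{proof}

The last lemma of this section says that, at some scale, a point observed at a random time carries little information about any short label attached to its starting point. We write $C_1:=(4C+2)\log(2q)$.

\begin{lemma}\label{scale}
Suppose that $K\geq2$, $\ell_0\geq K$ and $T$ are integers with $2C^2K^{K+1}\ell_0\leq T$, and let $\nu$ be a probability measure on $Z$. Then there is $\ell\in\{\ell_0,K\ell_0,\dots,K^{K-1}\ell_0\}$ such that $m:=C\ell$ has the following property. If $\bx$ has law $\nu$, if $\xi$ takes values in $\{0,1\}^m$, and if $\bt$ is uniform on $\{0,\dots,T-1\}$ and independent of $(\bx,\xi)$, then
\[
I\big(\pi_m(h^{\bt}\bx);\xi\big)\leq C_1m/K.
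\]
\end{lemma}

\begin{proof}
Put $\by=h^{\bt}\bx$, whose law depends only on $\nu$ and $T$. Let $Q_N(y):=(\pi_0(h^jy))_{0\leq j<N}$ and $H_N:=H(Q_N(\by))$, so that $0\leq H_N/N\leq\log q$. The $K$ differences $H_N/N-H_{KN}/(KN)$ for $N=2C^2K^i\ell_0$ and $0\leq i<K$ telescope. So there is an $i$ for which
\begin{equation}\label{flat}
H_N-H_{KN}/K\leq(N\log q)/K.
\end{equation}
We take $\ell=K^i\ell_0$. Then $N=2Cm$ and $K^2N\leq T$.

Let $0\leq j<K$. Conditionally on $\xi$, the laws of $h^{jN}\by=h^{\bt+jN}\bx$ and $\by$ differ by at most $jN/T\leq1/K$ on every event. So subadditivity and (I2) give
\begin{align*}
H_{KN}-m\log2&\leq H(Q_{KN}(\by)\mid\xi)\leq\sum_{j<K}H(Q_N(h^{jN}\by)\mid\xi)\\
&\leq K\big(H(Q_N(\by)\mid\xi)+(N\log q)/K+\log2\big).
\end{align*}
Dividing by $K$ and using \eqref{flat}, we find
\begin{equation}\label{infoQ}
I(Q_N(\by);\xi)=H_N-H(Q_N(\by)\mid\xi)\leq(2N\log q+m\log2)/K+\log2.
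\end{equation}

Now suppose that $Q_N(x)=Q_N(y)$. Since $N>Cm$, Lemma~\ref{compare} shows that $x$ and $y$ are $(g,m,\rho)$-close. So $\pi_m(x)$ and $\pi_m(y)$ are $(g,m,3\rho)$-close, and by \eqref{sep} they are equal if they have the same image under $g^m$. Thus $\pi_m$ takes at most $q$ values on each level set of $Q_N$, and
\[
I(\pi_m(\by);\xi)\leq I(Q_N(\by);\xi)+\log q.
\]
The result follows from \eqref{infoQ}, because $N=2Cm$ and $m\geq K$.
\end{proof}

\section{Proof of the main estimate}\label{sec5}

\begin{proof}[Proof of Proposition~\ref{key}]
Take $\gamma$ and $\ell_1$ from Lemma~\ref{upper}, and set $\eta:=\gamma/(4d)$. Given $\delta$ and $L$, choose an integer $K\geq2$ such that
\begin{equation}\label{chooseK}
\delta^{-2}\big(4+3\sqrt{C_1}\big)\sqrt{2L/K}<\gamma/2.
\end{equation}
Put $c:=\varepsilon/(8C^2K^{K+2})$, and choose $T_0$ such that $cKT_0\geq\max\{K,\ell_1\}$. Let $T\geq T_0$, and suppose for a contradiction that $\mu(B_T)>e^{-cT}$.

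The integer $\ell_0:=\lceil cKT\rceil$ is at most $2cKT$, so $2C^2K^{K+1}\ell_0\leq T$. We apply Lemma~\ref{scale} to $\nu:=\mu(\,\cdot\mid B_T)$, and obtain $\ell$ and $m=C\ell$. They satisfy
\begin{equation}\label{sizes}
\ell_1\leq\ell\leq\varepsilon T/4\qquad\text{and}\qquad m\geq cKT.
\end{equation}

\smallskip
\emph{Step 1: the coins.} We define a probability $\PP$ as follows. The point $\bx$ has law $\mu$, and we write $\bx_n:=g^n\bx$. Given $\bx$, the variables $\xi_0,\dots,\xi_{m-1}\in\{0,1\}$ are independent, with
\[
\PP(\xi_n=1\mid\bx)=\begin{cases}\delta/p_n(\bx_n)&\text{if }\bx_{n+1}\in W_n^\delta\\0&\text{otherwise.}\end{cases}
\]
The time $\bt$ is uniform on $\{0,\dots,T-1\}$ and independent of $\bx$ and $\xi:=(\xi_n)$. Let $\FF_n$ be the $\sigma$-algebra generated by $\bt$, $\bx_n$ and the $\xi_j$ with $n\leq j<m$. These $\sigma$-algebras decrease with $n$.

Given $\bx$, the law of $(\bt,(\xi_j)_{j\geq n})$ depends only on $\bx_n$. So under $\PP$, the law of $\bx$ given $\FF_n$ is its law given $\bx_n$. It follows that for $0\leq n<m$,
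\begin{align}
\PP(\bx_n=y,\ \xi_n=1\mid\FF_{n+1})&=\delta1_{W_n^\delta}(\bx_{n+1})\quad\text{for all }y\in g^{-1}(\bx_{n+1}),\label{uniform}\\
\PP(\xi_n=1\mid\FF_{n+L})&=d\delta\,u_n(\bx).\label{heads}
\end{align}

Put $\by:=h^{\bt}\bx$ and $V_n:=\pi_{m-n}(h^{\bt}\bx_n)$ for $0\leq n\leq m$. Then $V_0=\pi_m(\by)$, we have $V_{n+1}=g(V_n)$, and $V_n$ is $\FF_n$-measurable. By \eqref{star} and \eqref{digits}, the map $y\mapsto\pi_{m-n}(h^{\bt}y)$ is a bijection of $g^{-1}(\bx_{n+1})$ onto $g^{-1}(V_{n+1})$. This is where $*$-commutativity is crucial. With \eqref{uniform}, it shows that
\begin{equation}\label{transport}
\PP(V_n=v,\ \xi_n=1\mid\FF_{n+1})\ \text{ is the same for all }v\in g^{-1}(V_{n+1}).
\end{equation}

\smallskip
\emph{Step 2: conditioning on $B_T$.} Let $\QQ:=\PP(\,\cdot\mid\bx\in B_T)$. From now on, expectations, entropies and mutual informations are taken with respect to $\QQ$. Under $\QQ$ the point $\bx$ has law $\nu$, and $\bt$ is still uniform and independent of $(\bx,\xi)$. So Lemma~\ref{scale} gives
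\begin{equation}\label{smallinfo}
I(V_0;\xi)\leq C_1m/K.
\end{equation}
We have $\EE f(\by)=\EE A_Tf(\bx)\geq\lambda(f)+\varepsilon$, and $|\EE f(h^j\by)-\EE f(\by)|\leq j/T$ for all $j$. By \eqref{sizes}, it follows that $\EE A_\ell f(\by)\geq\lambda(f)+3\varepsilon/4$. So Lemma~\ref{upper} gives
\begin{equation}\label{toosmall}
H(V_0)\leq m(\log d-\gamma).
\end{equation}
We will contradict \eqref{toosmall}.

Let $D_n$ be the relative entropy of $\QQ|_{\FF_n}$ with respect to $\PP|_{\FF_n}$. Then
\[
0\leq D_{n+1}\leq D_n\leq-\log\mu(B_T)<cT\leq m/K.
\]
Put $e_n:=\sqrt{2(D_n-D_{n+L})}$. The chain rule and (I1) show that for every finite-valued $\FF_n$-measurable variable $U$,
\begin{equation}\label{change}
\EE\big\|\QQ(U\in\cdot\mid\FF_j)-\PP(U\in\cdot\mid\FF_j)\big\|_1\leq e_n\quad\text{for }n<j\leq n+L.
\end{equation}

We need two more families of error terms. Let $\GG_n\subset\FF_{n+L}$ be generated by those of $\xi_{n+L},\xi_{n+2L},\dots$ which are defined, and put
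\[
I_n:=I(V_n;\xi_n\mid V_{n+1})\qquad\text{and}\qquad J_n:=I(V_0;\xi_n\mid\GG_n).
\]
Since $V_n$ determines $V_{n+1}$, the chain rule gives
\[
\sum_{n<m}I_n\leq\sum_{n<m}I(V_n;\xi\mid V_{n+1})\leq I(V_0;\xi).
\]
The chain rule along each residue class modulo $L$ gives $\sum_{n<m}J_n\leq L\,I(V_0;\xi)$. Finally, $\sum_{n<m}e_n^2\leq2LD_0$ by telescoping. With \eqref{smallinfo} and the Cauchy--Schwarz inequality, these three bounds give
\begin{equation}\label{errors}
\frac1m\sum_{n<m}\big(4e_n+\sqrt{2I_n}+2\sqrt{2J_n}\big)\leq\big(4+3\sqrt{C_1}\big)\sqrt{2L/K}.
\end{equation}

\smallskip
\emph{Step 3: each digit is nearly uniform.} Fix $n<m$. For $v\in g^{-1}(V_{n+1})$ define
\[
r(v):=\QQ(V_n=v\mid V_{n+1})\qquad\text{and}\qquad w(v):=\QQ(V_n=v,\ \xi_n=1\mid V_{n+1}),
\]
and put
\[
s:=\sum_vw(v)=\QQ(\xi_n=1\mid V_{n+1})\qquad\text{and}\qquad\Delta_n:=\sum_v|r(v)-1/d|\leq2.
\]
By \eqref{transport} and \eqref{change}, the vector $\big(\QQ(V_n=v,\ \xi_n=1\mid\FF_{n+1})\big)_v$ is within expected $\ell^1$-distance $e_n$ of a vector with equal entries. Taking conditional expectations given $V_{n+1}$ shows that the same is true of $w$. Hence $\EE\sum_v|w(v)-s/d|\leq2e_n$. By (I1), we also have $\EE\sum_v|w(v)-s\,r(v)|\leq\sqrt{2I_n}$. Together these give
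\begin{equation}\label{weighted}
\EE(s\Delta_n)\leq2e_n+\sqrt{2I_n}.
\end{equation}

It remains to see that $s$ is rarely small. Put $\tau:=d\delta^2$ and $\Phi(\theta):=\max\{\tau-\theta,0\}$, which is convex and $1$-Lipschitz. Then
\begin{align*}
\EE\,\Phi(s)&\leq\EE\,\Phi\big(\QQ(\xi_n=1\mid V_0,\GG_n)\big)&&\text{by Jensen's inequality}\\
&\leq\EE\,\Phi\big(\QQ(\xi_n=1\mid\GG_n)\big)+\sqrt{2J_n}&&\text{by (I1)}\\
&\leq\EE\,\Phi\big(\QQ(\xi_n=1\mid\FF_{n+L})\big)+\sqrt{2J_n}&&\text{by Jensen's inequality}\\
&\leq\EE\,\Phi\big(d\delta\,u_n(\bx)\big)+e_n+\sqrt{2J_n}&&\text{by \eqref{change} and \eqref{heads}}\\
&\leq\tau\,\QQ\big(u_n(\bx)<\delta\big)+e_n+\sqrt{2J_n}.
\end{align*}
Since $\tau\Delta_n\leq s\Delta_n+2\Phi(s)$, we deduce from \eqref{weighted} that
\begin{equation}\label{onedigit}
\EE\Delta_n\leq2\,\QQ\big(u_n(\bx)<\delta\big)+\tau^{-1}\big(4e_n+\sqrt{2I_n}+2\sqrt{2J_n}\big).
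\end{equation}

\smallskip
\emph{Step 4: the contradiction.} Since $m\geq cT$, the definition of $B_T$ gives
\[
\frac1m\sum_{n<m}\QQ\big(u_n(\bx)<\delta\big)=\EE\,b_m(\bx)\leq\eta.
\]
We average \eqref{onedigit} over $n$, and use \eqref{errors} and \eqref{chooseK}:
\[
\frac dm\sum_{n<m}\EE\Delta_n\leq2d\eta+\delta^{-2}\big(4+3\sqrt{C_1}\big)\sqrt{2L/K}<\gamma.
\]
Now the chain rule and (I3) give
\[
H(V_0)\geq\sum_{n<m}H(V_n\mid V_{n+1})\geq\sum_{n<m}(\log d-d\,\EE\Delta_n)>m(\log d-\gamma).
\]
This contradicts \eqref{toosmall}.
\end{proof}

\section{Invariant KMS states}\label{sec6}

Let $h_1,\dots,h_k$ be $*$-commuting surjective local homeomorphisms of $Z$, and let $X$ be the product system of \cite[Proposition~3.2]{AaHR}. For $m\in\N^k$ the fibre $X_m$ is $C(Z)$, with
\[
\langle x,y\rangle(z)=\sum_{h^m(w)=z}\overline{x(w)}y(w),
\]
and the product of $x\in X_m$ and $y\in X_n$ is $x\,(y\circ h^m)$. The Nica--Toeplitz algebra $\NT(X)$ is the closed span of the elements $\psi_m(x)\psi_n(y)^*$. A vector $r\in(0,\infty)^k$ defines a dynamics by $\alpha_t(\psi_m(x))=e^{itr\cdot m}\psi_m(x)$. The \emph{measure} of a state is the probability measure given by its restriction to $\psi_0(C(Z))$. We write $R_i$ for the operator $R$ of \S\ref{measures} associated to $h_i$.

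Suppose that the coordinates of $r$ are rationally independent, that $\beta>0$, and that $\phi$ is a KMS$_\beta$ state with measure $\mu$. Then Propositions~4.1 and~5.1 of \cite{AaHR} say that $\mu\geq e^{-\beta r_i}R_i\mu$ for every $i$, and that
\begin{equation}\label{kms}
\phi\big(\psi_m(x)\psi_n(y)^*\big)=\delta_{m,n}\,e^{-\beta r\cdot m}\int\langle y,x\rangle\,d\mu.
\end{equation}
When each $h_i$ is $d_i$-to-one and $\beta r_i>\log d_i$ for all $i$, Theorem~6.1 of \cite{AaHR} parametrises the KMS$_\beta$ states by the positive measures $\varepsilon$ of total mass $\prod_i(1-d_ie^{-\beta r_i})$, through $\mu=\sum_{n\in\N^k}e^{-\beta r\cdot n}R_1^{n_1}\cdots R_k^{n_k}\varepsilon$.

\begin{cor}\label{unique}
Suppose that $k\geq2$, and that $h_1,\dots,h_k$ are $*$-commuting, expanding and mixing, with degrees $d_i$. Suppose that the coordinates of $r$ are rationally independent, and that $\beta r_i>\log d_i$ for all $i$. Then exactly one KMS$_\beta$ state of $(\NT(X),\alpha)$ has a measure which is invariant under both $h_1$ and $h_2$. That measure is $\lambda$, and it is invariant under every $h_i$.
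\end{cor}

\begin{proof}
By Lemma~\ref{basic}, the maps have a common equilibrium measure $\lambda$, and $R_i\lambda=d_i\lambda$. The parameter $\varepsilon=\prod_i(1-d_ie^{-\beta r_i})\lambda$ gives a KMS$_\beta$ state with measure $\lambda$. Conversely, suppose that the measure $\mu$ of a KMS$_\beta$ state is invariant under $h_1$ and $h_2$. The relation $\mu\geq e^{-\beta r_1}R_1\mu$ then says that $\mu$ has finite energy for $g=h_1$. So $\mu=\lambda$ by Theorem~\ref{main}(c), and \eqref{kms} determines the state.
\end{proof}

Next we describe the approach to equilibrium. Let $(g,h)$ be an expanding pair, and apply the construction above with $k=1$, $h_1=g$ and $r=1$. Then $\NT(X)$ is the Toeplitz algebra $\TT_g$ of the correspondence of $g$. The map $x\mapsto x\circ h$ preserves products in $X$, and $*$-commutativity gives $\langle x\circ h,y\circ h\rangle=\langle x,y\rangle\circ h$ in every fibre. So the universal property of $\TT_g$ gives a unital endomorphism $\Theta$ such that $\Theta(\psi_m(x))=\psi_m(x\circ h)$. It commutes with $\alpha$.

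\begin{cor}\label{return}
Let $(g,h)$ be an expanding pair and $\beta>0$. Suppose that $\phi$ is a KMS$_\beta$ state of $(\TT_g,\alpha)$ whose measure is $g$-invariant. Then $\phi\circ\Theta^t$ converges weak$^*$, as $t\to\infty$ in a set of density one, to the KMS$_\beta$ state with measure $\lambda$.
\end{cor}

\begin{proof}
The measure $\mu$ of $\phi$ has finite energy with constant $e^{-\beta}$. The state $\phi\circ\Theta^t$ is the KMS$_\beta$ state given by \eqref{kms} with $h^t_*\mu$ in place of $\mu$. By Theorem~\ref{main}(c), these states converge on every spanning element, and hence weak$^*$. The KMS$_\beta$ states form a weak$^*$ closed set, so the limit is one of them.
\end{proof}

There are many states to which Corollary~\ref{return} applies. Every $g$-invariant measure of finite energy is the measure of a KMS$_\beta$ state for all large $\beta$, by Proposition~4.3 and Theorem~6.1 of \cite{AaHR}.

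\section{Cellular automata and $1$-coaligned $2$-graphs}\label{sec7}

Let $\mathsf A$ be a finite set with at least two elements, and let $l<l'$ be integers. A cellular automaton
\[
F:\mathsf A^\Z\to\mathsf A^\Z,\qquad F(x)_i=\varphi(x_{i+l},\dots,x_{i+l'}),
\]
is \emph{bipermutive} if $\varphi$ is a bijection in its first variable when the others are fixed, and likewise in its last variable. We say that $F$ \emph{randomises} a probability measure $\mu$ if $F^t_*\mu$ converges weak$^*$ to the uniform Bernoulli measure as $t\to\infty$ in a set of density one. This implies convergence of the Ces\`aro means.

\begin{thm}\label{CA}
Let $F$ be a bipermutive cellular automaton, and let $\mu$ be a shift-invariant probability measure on $\mathsf A^\Z$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] For every $a\in\mathsf A$ we have $\mu(x_0=a\mid x_1,x_2,\dots)>0$ almost surely.
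\item[(b)] The alphabet has two elements, and $\mu$ is a $K$-measure which is not a point mass.
\end{itemize}
Then $F$ randomises $\mu$. If $l=0$, then in addition the $F$-orbit of $\mu$-almost every configuration equidistributes for the uniform Bernoulli measure.
\end{thm}

Condition (a) holds for all Bernoulli and Markov measures of full support. It also holds for every shift-invariant Gibbs measure of an absolutely summable interaction, because the one-sided conditional probabilities are averages of the two-sided ones.

\begin{proof}
Put $k=l'-l$ and $Z=\mathsf A^\N$. Let $g$ be the shift on $Z$, and define $h(x)_i=\varphi(x_i,\dots,x_{i+k})$. The maps commute, and
\[
h(az)=\varphi(a,z_0,\dots,z_{k-1})\,h(z)\quad\text{for }a\in\mathsf A\text{ and }z\in Z.
\]
So permutivity in the first variable says that $g$ and $h$ $*$-commute. Permutivity in the last variable shows that
\[
x_{[0,(n+1)k)}\longmapsto\big(x_{[0,k)},\,h(x)_{[0,nk)}\big)
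\]
is a bijection for every $n$. By induction, $x\mapsto(h^j(x)_{[0,k)})_{j\geq0}$ is a conjugacy from $h$ to the full one-sided shift on $\mathsf A^k$. Thus $(g,h)$ is an expanding pair, and its equilibrium measure is the uniform Bernoulli measure.

Let $\mu^+$ be the marginal of $\mu$ on $Z$. In case (a) we have $\mu^+(W)=1$. In case (b) the tail $\BB_\infty$ is trivial modulo $\mu^+$. If we had $\mu^+(W)=0$, then $x_0$ would almost surely be a function of $g(x)$, because there are only two letters. Every Borel set would then agree with a tail set modulo $\mu^+$, and $\mu$ would be a point mass. So in both cases $\mu^+$ is nondegenerate.

The measure $F^t_*\mu$ is shift-invariant, and its marginal on $Z$ is $h^t_*\mu^+$. So Theorem~\ref{main}(c) shows that $F$ randomises $\mu$. If $l=0$, then the projection onto $Z$ intertwines $F$ and $h$. Theorem~\ref{main}(b) then gives equidistribution for functions of the coordinates $i\geq0$, and shift-invariance extends it to all cylinder functions.
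\end{proof}

For the one-sided automaton $h$ we do not need shift-invariance. For example, Theorem~\ref{main} applies, with its exponential bound, to every product measure on $\mathsf A^\N$ whose one-letter probabilities are bounded below.

\begin{example}
Let $*$ be the multiplication of a Latin square on $\mathsf A$. There is a $2$-graph $\Lambda$ with one vertex, edges $e_a$ and $f_a$ of the two degrees for $a\in\mathsf A$, and factorisations $e_af_b=f_ae_{a*b}$. It is $1$-coaligned by \cite[Lemma~8.4]{AaHR}. An infinite path is determined by its first row $e_{x_0}e_{x_1}\cdots$, and this identifies $\Lambda^\infty$ with $\mathsf A^\N$. The two shifts of $\Lambda^\infty$ become $g$ and the automaton $h(x)_i=x_i*x_{i+1}$. So Theorem~\ref{main} and Corollaries~\ref{unique} and~\ref{return} apply to all these graphs, whether or not the Latin square comes from a group.
\end{example}

\begin{remark}\label{sharp}
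Simple examples show the role of the hypotheses in Theorem~\ref{main}. Let $g$ be the shift on $\{0,1\}^\N$, and let $\mu$ be the Bernoulli measure in which $1$ has probability $p\notin\{0,\tfrac12,1\}$. Taking $h=g$ shows that commutativity cannot replace $*$-commutativity. Taking $h=\mathrm{id}$ shows that some hypothesis on $h$ beyond $*$-commutativity is needed.

Now take $h(x)_i=x_i+x_{i+1}$ modulo $2$. Then $h^{2^j}(x)_0=x_0+x_{2^j}$ equals $1$ with probability $2p(1-p)\neq\tfrac12$. So the exceptional times in part (c) cannot be removed. Finally, let $\nu_0$ be the measure under which the even coordinates are independent and uniform and the odd coordinates are $0$. Then $\nu=\tfrac12(\nu_0+g_*\nu_0)$ is ergodic for $g$ with positive entropy, and it is invariant under $h^2$. So positive entropy cannot replace nondegeneracy.
\end{remark}

\end{document}
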